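# One delay suffices: every smooth map is the return map of a negative feedback equation ẋ(t) = f(x(t−1))

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known realization theorems for scalar delay equations use a number of delays that grows with the dimension of the dynamics. We show that one delay is enough. For every $n$ and every bounded smooth map $G:\mathbb R^n\to\mathbb R^n$, there is a smooth negative feedback $f$ such that the first return map of $\dot x(t)=f(x(t-1))$ on an invariant $n$-disk is exactly $G$. Every slowly oscillating solution reaches this disk in finite time. Consequently, every vector field on a closed manifold, multiplied by a rotation, is realized exactly on an attracting invariant manifold. We also determine, up to orbit equivalence, all flows that occur on closed manifolds of slowly oscillating solutions.

## 1. Introduction

Which dynamics can a scalar delay equation with a given number of delays have? We study this question for the prototype of delayed negative feedback,

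$$\dot x(t)=f(x(t-1)).\tag{1}$$

Throughout, smooth means $C^\infty$.

### Previous results

**Realization.** Hale [6] and Faria and Magalhães [4] realized finite jets of vector fields on center manifolds of delay equations. Rybakowski [13] realized vector fields themselves on invariant manifolds. In these results the number of delays grows with the dimension.

Faria and Magalhães [5] and Buono and Bélair [2] found restrictions on the flow near an equilibrium when there are too few delays. Choi and LeBlanc [3] proved that $p$ delays generically suffice to realize every finite jet of the radial part of a nonresonant $p$-fold Hopf normal form, and that $p-1$ delays do not.

**One delay.** If $f'<0$, equation (1) obeys a Poincaré–Bendixson theorem (Mallet-Paret and Sell [11]). Under a boundedness assumption, its slowly oscillating solutions then have an attractor of dimension at most two (Walther [16]).

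Without monotonicity, chaotic examples with one delay were constructed by Walther [15], Peters [12], and an der Heiden and Walther [7]. Lani-Wayda and Walther [10] found transverse homoclinic orbits for (1) with smooth negative feedback. Lani-Wayda [9] found them for an $f$ with a single extremum. See [8] and the introduction of [14] for overviews.

These results exhibit particular kinds of dynamics. To my knowledge, no realization theorem for arbitrary dynamics, even an approximate one, was known with a number of delays independent of the dimension.

### New results

Let $\mathcal N$ be the set of smooth $f:\mathbb R\to\mathbb R$ that are constant near $+\infty$ and near $-\infty$ and satisfy

$$xf(x)<0\quad(x\ne0),\qquad f'(0)<0.$$

Equation (1) generates a semiflow $\Phi^t$ on $\mathcal C=C([-1,0])$. We write $x_t(s)=x(t+s)$.

A solution is *slowly oscillating* if its zeros in some interval $[t_0,\infty)$ are pairwise more than $1$ apart. The natural section for such solutions is

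$$\Sigma=\{\phi\in\mathcal C:\ \phi(0)=0,\ \phi<0\text{ on }[-1,0)\}.$$

If $x(\zeta)=0$ and $x$ has no zero in $[\zeta-1,\zeta)$, then $x$ is strictly monotone on $[\zeta,\zeta+1]$ and changes sign at $\zeta$. Hence all zeros of a solution starting in $\Sigma$ are more than $1$ apart.

**Theorem 1.** *Let $n\ge1$, $M=4n+11$ and $T=M+2+1/M$. Let $G:\mathbb R^n\to\mathbb R^n$ be any smooth map with image in a closed ball $B$. There are $f\in\mathcal N$ and a smooth embedding $\iota:B\to\mathcal C$, with values in $\Sigma$, such that:*

*(i) The solution starting at $\iota(z)$ first returns to $\Sigma$ at time $T$, and*
$$\Phi^T(\iota(z))=\iota(G(z))\qquad(z\in B).$$

*(ii) Every slowly oscillating solution satisfies $x_t\in\iota(B)$ for some $t$.*

*(iii) There are a neighborhood $U$ of $\iota(B)$ in $\mathcal C$ and a continuous function $t:U\to(0,3T)$, equal to $2T$ on $\iota(B)$, with $\Phi^{t(\phi)}(\phi)\in\iota(B)$ for all $\phi\in U$.*

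Thus the long-time dynamics of the slowly oscillating solutions can be prescribed at will. No approximation, truncation or genericity assumption is involved.

**Corollary 2.** *Let $h$ be a smooth diffeomorphism of a closed manifold $Q$. For some $f\in\mathcal N$, equation (1) has a smooth invariant manifold $\mathcal M$ on which it is smoothly conjugate to the suspension of $h$ with constant return time $T$. The number $T$ depends only on $Q$, and $\Phi^{5T}$ maps a neighborhood of $\mathcal M$ into $\mathcal M$.*

*In particular, for every smooth vector field $X$ on $Q$, the system*
$$\dot z=X(z),\qquad\dot\theta=1\qquad\text{on }Q\times\mathbb R/T\mathbb Z$$
*is smoothly conjugate to an equation (1) on an attracting invariant manifold.*

A vector field on a ball extends to a sphere, and parameters can be treated as variables. So all the radial normal forms and unfoldings of [3] occur with a single delay, as do those with resonances or Jordan blocks. The equilibrium is replaced by a periodic orbit, which is why the restrictions of [2, 3, 5] do not apply.

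Other choices of $h$ or $G$ give attracting quasiperiodic tori of every dimension, Smale–Williams attractors, and hyperbolic attractors with any number of unstable directions.

The next result identifies the only obstruction.

**Corollary 3.** *For a smooth flow on a closed manifold, the following are equivalent.*

*(a) It has a global cross-section.*

*(b) For some $f\in\mathcal N$, it is smoothly orbit equivalent to the flow of (1) on a closed invariant manifold formed by solutions on $\mathbb R$ whose zeros are pairwise more than $1$ apart.*

Robust dynamics also occurs with polynomial feedback and with damping.

**Corollary 4.** *In Corollary 2 let $Q$ be connected, and let $\mathcal U$ be a $C^1$ neighborhood of $h$. There is a polynomial $\tilde f$, with $x\tilde f(x)<0$ for $x\ne0$, such that for all small $\mu\ge0$ the equation*
$$\dot x(t)=-\mu x(t)+\tilde f(x(t-1))$$
*has an attracting invariant $C^1$ manifold whose return map is $C^1$ conjugate to an element of $\mathcal U$. In particular, every structurally stable diffeomorphism of $Q$ occurs, up to topological conjugacy.*

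The function $f$ is built from $G$. We make no claim about a specific nonlinearity such as that of Mackey and Glass, or about rapidly oscillating solutions.

### Outline

As in [7, 12, 15], we use a feedback that is locally constant outside a small set. The relevant solutions are then a sawtooth wave with a piecewise constant phase shift. We store a point of $\mathbb R^n$ in $n$ successive values of the phase.

We modify $f$ near the levels that the sawtooth visits at times $\sigma,\sigma+1,\dots,\sigma+N$. The resulting jumps of the phase are governed by a triangular system of ODEs, which we call a cascade (Section 2).

The central step is that a cascade built from $2n+6$ functions of one variable can compute any smooth function of $n$ variables exactly (Section 3). Each Fourier mode is computed in its own short time window. Sections 4 and 5 insert two cascades into $f$ and analyze the resulting equation.

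## 2. Cascades

Call $g\in C_c^\infty(\mathbb R)$ *admissible* if $g>-1$ and $\int g=0$. A smooth function that exceeds $-1$ on a compact interval agrees there with an admissible one. Indeed, cut it off and correct the integral with a wide, low bump far away.

A *cascade* is a sequence $g_0,g_1,\dots$ of admissible functions, all but finitely many zero, together with the system

$$\dot y_0=1,\qquad\dot y_{j+1}=1+g_j(y_j).\tag{2}$$

We call $y_j$ *layer $j$*. Its speed is bounded below by a positive constant. For each *input* $b=(b_0,b_1,\dots)$ there is a unique solution with $y_j(t)=t+b_j$ near $t=-\infty$. Near $t=+\infty$ it satisfies $y_j(t)=t+b_j+\Delta_j$, where the *jumps* are

$$\Delta_0=0,\qquad\Delta_{j+1}=\int g_j(y_j(t))\,dt.$$

We use four elementary facts.

**(C1) Causality.** The solution depends smoothly on the input. Both $y_j-b_j$ and $\Delta_j$ depend only on the $b_i$ and $g_i$ with $i<j$. Adding a constant $c$ to all inputs replaces $y_j(t)$ by $y_j(t+c)$ and does not change the jumps.

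**(C2) Boundedness.** The jumps are bounded uniformly over all inputs, because $|\Delta_{j+1}|\le\|g_j\|_{L^1}/\inf\dot y_j$.

**(C3) Concatenation.** Given cascades $g,\tilde g$ and a bounded set of inputs, the cascade $g_j+\tilde g_j(\cdot-L)$ acts, for large $L$, as $b\mapsto b+\Delta(b)$ followed by $b\mapsto b+\tilde\Delta(b)$. This holds because all layers leave the first supports before any layer reaches the second ones.

**(C4) Read-out.** Fix $g_0,\dots,g_{j-1}$ and a bounded set of inputs. Some compact interval $I$ contains $y_j(t)$ whenever $\dot y_j(t)\ne1$. Given any smooth $\gamma$, take a constant $c$ with $\gamma+c>-1$ on $I$, and an admissible $g_j$ equal to $\gamma+c$ on $I$. Since $\int g_j(y_j)\dot y_j\,dt=0$,

$$\Delta_{j+1}=\int g_j(y_j)(1-\dot y_j)\,dt=\int\gamma(y_j)(1-\dot y_j)\,dt-c\Delta_j.\tag{3}$$

We will evaluate the last integral on pulses. Let $0\le\Gamma\in C_c^\infty$ with $\Gamma'>-1$, and define $\psi$ by $\psi(s+\Gamma(s))=\Gamma(s)$. Then $\psi\ge0$ and $\int\psi=\int\Gamma$, and $\psi$ is supported in any interval that supports $\Gamma$. For $y(t)=t+b+\Gamma(t+b-d)$, with $b,d\in\mathbb R$, integration by parts gives

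$$\int\gamma(y)(1-\dot y)\,dt=-\int\gamma(d+s+\Gamma(s))\,\Gamma'(s)\,ds=\int\gamma'(d+r)\,\psi(r)\,dr.\tag{4}$$

Now let the input $b=b(z)$ depend continuously on $z$ in a compact cube $K\subset\mathbb R^n$. A cascade *writes $H:K\to\mathbb R$ in layer $j\ge1$* if $g_i=0$ for $i\ge j$ and, for every $z\in K$,

$$\Delta_j(b(z))=H(z),\qquad\Delta_i(b(z))=0\quad(i\ne j).$$

Let $W_j(b)$ be the set of functions that can be written in layer $j$. It depends only on $b_0,\dots,b_{j-1}$.

**Lemma 5.**

*(a) $W_j(b)$ is a vector space.*

*(b) $W_j(b)\subset W_{j+1}(b)$.*

*(c) Let $i<j$, and let $b'$ be obtained by adding an element of $W_i(b)$ to $b_i$. Then $W_j(b')\subset W_j(b)$.*

*(d) Every polynomial in $b_j-b_{j-1}$ belongs to $W_{j+1}(b)$.*

*Proof.* (a) Sums are obtained by concatenation. To multiply by $\lambda$, apply (C4) in layer $j-1$ with $\gamma=\lambda g_{j-1}$. The constant $c$ has no effect because $\Delta_{j-1}=0$.

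(b) Let $H\in W_j(b)$. Write $-H$ in layer $j$, and choose $g_j$ by (C4) with $\gamma=0$ and $c=1$. Then $\Delta_j=-H$ and $\Delta_{j+1}=H$. Follow this by a cascade that writes $H$ in layer $j$.

(c) First write $b_i'-b_i$ in layer $i$. Then apply the cascade designed for $b'$. Finally write $b_i-b_i'$ in layer $i$. This is the compute–use–uncompute device of reversible computation.

(d) Take $g_{j-1}=\Gamma'$, with $\Gamma\ne0$ as in (4), and $g_i=0$ for $i<j-1$. Then $y_j=t+b_j+\Gamma(t+b_{j-1})$ and $\Delta_j=0$. By (3) and (4),
$$\Delta_{j+1}=\int\gamma'(d+r)\psi(r)\,dr,\qquad d=b_j-b_{j-1}.$$
As an operator on polynomials $\gamma'$, the right side is triangular with diagonal entries $\int\psi>0$. It therefore produces every polynomial in $d$. ∎

## 3. Cascades compute every smooth function

**Proposition 6.** *Let $b(z)=(z_1,\dots,z_n,0,0,\dots)$ for $z\in K$. Then $W_{2n+6}(b)$ contains the restriction of every smooth $H:\mathbb R^n\to\mathbb R$.*

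We need two lemmas. The first stores $z$ in the Taylor coefficients of a single layer at a single point.

**Lemma 7.** *Let $K'\subset\mathbb R^n$ be a compact cube. There are polynomial inputs $b_0(z),\dots,b_{n+1}(z)$ and admissible $g_0,\dots,g_n$ such that, for $z\in K'$,*
$$\Delta_1=\dots=\Delta_{n+1}=0,\qquad y_{n+1}(0)=0,\qquad\dot y_{n+1}(0)=1.$$
*Moreover, if $S(\cdot,z)$ is the inverse function of $y_{n+1}(\cdot,z)$, then*
$$Z(z)=(\partial_y^2S,\dots,\partial_y^{n+1}S)(0,z)$$
*agrees on $K'$ with a diffeomorphism of $\mathbb R^n$.*

*Proof.* Put $(q_0,\dots,q_{n+1})=(z_n,\dots,z_1,0,0)$. We arrange that

$$y_j(0)=q_j,\qquad\dot y_{j+1}=1+\alpha_jy_j\quad(|t|\le1),\tag{5}$$

with constants $\alpha_j>0$.

Write $v_j=y_j-t-b_j$, which does not depend on $b_j$. Our induction hypothesis is that $v_j=\partial_t^{\,n+1-j}V_j$, where $V_j(t,z)$ is smooth, has compact support in $t$ uniformly for $z\in K'$, and is polynomial on $[-1,1]\times K'$. We start with $V_0=0$.

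Given $V_j$, set $b_j=q_j-v_j(0,z)$. This is a polynomial in $z$, and it gives $y_j(0)=q_j$.

If $j\le n$, choose a compact interval $I$ containing $t+b_j$ and $y_j(t)$ whenever $z\in K'$ and either $|t|\le1$ or $v_j(t,z)\ne0$. Let $k=n+1-j$. Choose $P\in C_c^\infty$ equal to $y^{k+1}/(k+1)!$ on $I$, and put $g_j=\alpha_jP^{(k)}$. For small $\alpha_j>0$ this is admissible, and $g_j(y)=\alpha_jy$ on $I$. For all $t$ we then have
$$\dot v_{j+1}=g_j(y_j)=g_j(t+b_j)+\alpha_jv_j.$$
So $V_{j+1}=\alpha_j\bigl(P(t+b_j)+V_j\bigr)$ continues the induction. Thus (5) holds. Each $v_j$ has compact support, so the jumps vanish.

By (5), $\dot y_{n+1}(0)=1$ and
$$y_{n+1}^{(i+1)}(0)=\alpha_n\cdots\alpha_{n-i+1}(1+\alpha_{n-i}z_i),\qquad1\le i\le n.$$
The derivative $\partial_y^{i+1}S(0,z)$ equals $-y_{n+1}^{(i+1)}(0)$ plus a polynomial in the lower derivatives of $y_{n+1}$ at $0$. Hence $Z_i$ is a nonzero multiple of $z_i$ plus a polynomial in $z_1,\dots,z_{i-1}$. Such a map is a diffeomorphism. ∎

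The second lemma says that Fourier expansions tolerate errors in the exponentials. On $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$ put
$$\|F\|_s=\sum_k(1+|k|)^s|\hat F(k)|,\qquad s=0,1,2,\dots,$$
where $|k|$ is the maximum norm.

**Lemma 8.** *Let $H\in C^\infty(\mathbb T^n)$, and let $D_0,D_1,\dots$ be positive numbers with $D_0\le1/2$. There are numbers $L_s$ with the following property. Whenever functions $E_k$, $k\in\mathbb Z^n$, satisfy $\|E_k\|_s\le D_s$ for all $k$ and $s$, one can write*
$$H(w)=\sum_kc_ke^{ik\cdot w}(1+E_k(w)),\qquad|c_k|\le L_s(1+|k|)^{-s}\ \text{ for all }k,s.$$

*Proof.* Let $\mathcal EF=\sum_k\hat F(k)e^{ik\cdot w}E_k$. Then $\|\mathcal EF\|_0\le\frac12\|F\|_0$. For $s\ge1$, the inequality
$$(1+|k+l|)^s\le(1+|k|)^s+2^s(1+|k|)^{s-1}(1+|l|)^s$$
gives
$$\|\mathcal EF\|_s\le\tfrac12\|F\|_s+2^sD_s\|F\|_{s-1}.$$
The iterates of $F\mapsto H-\mathcal EF$, starting at $0$, converge in $\|\cdot\|_0$. They satisfy $\|F\|_s\le L_s$, where
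$$L_0=2\|H\|_0,\qquad L_s=2\bigl(\|H\|_s+2^sD_sL_{s-1}\bigr).$$
Take for $c_k$ the Fourier coefficients of the limit. ∎

### Proof of Proposition 6

**Step 1: preparing the inputs.** By Lemma 5(a), (b) and (d), every linear form $\ell(z)$ belongs to $W_{n+1}(b)$. Adding $\ell$ to $b_{n+1}$ makes $b_{n+1}-b_n=\ell$. So (c) and (d) give $\ell^k\in W_{n+2}(b)$ for all $k\ge0$. Powers of linear forms span the polynomials, so $W_{n+2}(b)$ contains every polynomial.

By (b) and repeated use of (c), we may replace $b_{n+2},\dots,b_{2n+5}$ by arbitrary polynomials. Set $g_0=\dots=g_{n+1}=0$ and renumber the layers so that layer $n+2$ becomes layer $0$. It now suffices to write $H$ in layer $n+4$ for some choice of polynomial inputs $b_0,\dots,b_{n+3}$.

Apply Lemma 7 on a cube $K'$ whose interior contains $K$, and put $b_{n+2}=b_{n+3}=0$. Choose $\omega>0$ so that $w=\omega Z(z)$ lies in $(-1,1)^n\subset\mathbb T^n$ for $z\in K'$. Fix a smooth cutoff $\chi_0$ that is supported in the interior of $K'$ and equals $1$ on $K$. Using the coordinate $w$, we regard smooth multiples of $\chi_0$ as functions on $\mathbb T^n$.

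It remains to choose $g_{n+1}$, $g_{n+2}$ and $g_{n+3}$.

**Step 2: one interval for each Fourier mode.** List $\mathbb Z^n$ as $k_1,k_2,\dots$ in order of nondecreasing norm. Then $|k_\nu|\le\nu\le(2|k_\nu|+1)^n$. For $0<\rho\le1/2$, to be fixed below, put
$$\delta_\nu=\frac{\rho}{10\nu^4},\qquad r_\nu=\frac{\rho}{\nu^3}+5\delta_\nu,\qquad J_\nu=[r_\nu-5\delta_\nu,\ r_\nu+4\delta_\nu].$$
These intervals are disjoint, $J_{\nu+1}$ lies to the left of $J_\nu$, and $J_\nu\subset(0,2\rho\nu^{-3}]$.

Let $\beta_\nu\ge0$ be a rescaled copy of a fixed smooth bump, with integral $1$ and support in $[r_\nu-5\delta_\nu,r_\nu-4\delta_\nu]$. Define
$$w_\nu(z)=\omega\int\beta_\nu(y)\,(\partial_y^2S,\dots,\partial_y^{n+1}S)(y,z)\,dy.$$
Since $S$ is smooth, $\|w_\nu-w\|_{C^s(K')}\le C_s\rho\nu^{-3}$ for every $s$.

Let $(a_\nu)$ be any positive nonincreasing sequence that decreases faster than every power of $\nu$. Put
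$$\xi_\nu=a_\nu k_\nu-a_{\nu+1}k_{\nu+1},\qquad\theta_\nu(z)=\frac1{a_\nu}\sum_{l\ge\nu}\xi_l\cdot w_l(z).$$
We have $\sum_{l\ge\nu}\xi_l=a_\nu k_\nu$, and $|\xi_l|\le3la_\nu$ for $l\ge\nu$. Since $\sum l^{-2}<\infty$, it follows that

$$\theta_\nu=k_\nu\cdot w+e_\nu,\qquad\|e_\nu\|_{C^s(K')}\le C_s'\rho.\tag{6}$$

The constants $C_s'$ do not depend on $\nu$, on $\rho$, or on the sequence $(a_\nu)$. This independence allows us to choose the sequence afterwards.

**Step 3: choosing the constants.** By (6), the functions $E_{k_\nu}=\chi_0(e^{ie_\nu}-1)$ satisfy $\|E_{k_\nu}\|_s\le C_s''\rho$, with the same uniformity. By Lemma 7, $|y_{n+1}(t)-t|\le Ct^2$ for $|t|\le1$ and $z\in K$. Fix $\rho$ so small that $C_0''\rho\le1/2$ and

$$|y_{n+1}(t)-t|\le4C\rho^2\nu^{-6}\le\delta_\nu\qquad(t\in J_\nu,\ z\in K,\ \nu\ge1).\tag{7}$$

Lemma 8, applied to $\chi_0H$, gives

$$H(z)=\sum_\nu\operatorname{Re}\bigl(c_\nu e^{i\theta_\nu(z)}\bigr)\quad(z\in K),\qquad|c_\nu|\le\bar c_\nu:=\inf_sL_s(1+|k_\nu|)^{-s}.\tag{8}$$

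The coefficients $c_\nu$ depend on $(a_\nu)$, but the bounds $\bar c_\nu$ do not. These bounds are nonincreasing and decrease faster than every power of $\nu$.

Define $\lambda_\nu$ by $e^{-\lambda_\nu}=(\bar c_\nu+e^{-\nu})/(\bar c_1+1)$. Then $\lambda_\nu$ is positive and nondecreasing, and $\lambda_\nu/\log\nu\to\infty$. Now set
$$a_\nu=a\exp\bigl(-\sqrt{\lambda_\nu\log\nu}\bigr),\qquad h_\nu=h\,e^{-\lambda_\nu/2},$$
with positive constants $a$ and $h$. The sequence $(a_\nu)$ has the properties required in Step 2, and

$$c_\nu=O(h_\nu^2),\qquad\sum_\nu h_\nu a_\nu^{-s}<\infty\quad\text{for every }s.\tag{9}$$

Since $|\theta_\nu|=O(\nu)$ on $K$, we can take $a$ so small that $a_\nu\le\delta_\nu$ and $a_\nu|\theta_\nu|\le\delta_\nu$ for all $\nu$.

**Step 4: sampling.** Put
$$g_{n+1}=\omega\sum_\nu\sum_{i=1}^n(-1)^i\,\xi_{\nu,i}\,\beta_\nu^{(i)}.$$
The $\nu$-th term has $C^s$ norm $O(\nu a_\nu\delta_\nu^{-n-s-1})$, so the series converges in every $C^s$. Its sum has integral zero and is admissible if $a$ is small enough. Fix such an $a$.

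Suppose $|t-r_\nu|\le3\delta_\nu$. By (7), $|y_{n+1}(t)-r_\nu|\le4\delta_\nu$. So at time $t$, layer $n+1$ has crossed the supports of the $\beta_l$ with $l\ge\nu$ and has not reached the others. Changing variables and integrating by parts,

$$y_{n+2}(t)-t=\int_{-\infty}^{y_{n+1}(t)}g_{n+1}(y)\,\partial_yS(y,z)\,dy=\sum_{l\ge\nu}\xi_l\cdot w_l=a_\nu\theta_\nu(z).\tag{10}$$

**Step 5: pulses.** Fix a smooth $\Gamma\ge0$ supported in $[-1,1]$ with integral $1$. Put
$$\Gamma_\nu(y)=h_\nu\,\Gamma\Bigl(\frac{y-r_\nu}{a_\nu}\Bigr),\qquad g_{n+2}=\sum_\nu\Gamma_\nu'.$$
By (9), $g_{n+2}$ is smooth, and it is admissible if $h$ is small enough. Fix such an $h$.

By (10), the increasing function $y_{n+2}$ crosses the whole support of $\Gamma_\nu$ while $|t-r_\nu|\le2\delta_\nu$. Therefore
$$y_{n+3}(t)=t+\sum_\nu\Gamma_\nu\bigl(t+a_\nu\theta_\nu(z)\bigr),\qquad\Delta_{n+3}=0,$$
and the pulses in this sum have disjoint supports.

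**Step 6: read-out.** Let $\psi_\nu$ be associated with $\Gamma_\nu$ as in (4). It is nonnegative, is supported in $[r_\nu-a_\nu,r_\nu+a_\nu]$, and has integral $h_\nu a_\nu$. Hence the number
$$P_\nu=\int\psi_\nu(r)\,e^{-i(r-r_\nu)/a_\nu}\,dr$$
satisfies $|P_\nu|\ge h_\nu a_\nu\cos1$.

Let $\chi_1$ be a smooth cutoff that equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Put
$$\gamma(y)=\sum_\nu\chi_1\Bigl(\frac{y-r_\nu}{\delta_\nu}\Bigr)\operatorname{Re}\Bigl(\frac{ia_\nu c_\nu}{P_\nu}\,e^{-i(y-r_\nu)/a_\nu}\Bigr).$$
The $\nu$-th term has $C^s$ norm $O(h_\nu a_\nu^{-s})$, so $\gamma$ is smooth by (9). For $|y-r_\nu|\le2\delta_\nu$,
$$\gamma'(y)=\operatorname{Re}\bigl(c_\nu P_\nu^{-1}e^{-i(y-r_\nu)/a_\nu}\bigr).$$

Choose $g_{n+3}$ by (C4), and apply (4) to each pulse with $d=-a_\nu\theta_\nu$. By (8),
$$\Delta_{n+4}=\sum_\nu\int\gamma'(r-a_\nu\theta_\nu)\,\psi_\nu(r)\,dr=\sum_\nu\operatorname{Re}\bigl(c_\nu e^{i\theta_\nu}\bigr)=H.$$

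The only other jump that may be nonzero is $\Delta_{n+2}$. The truncated cascade $g_0,\dots,g_{n+1}$ writes this function in layer $n+2$. By Lemma 5(a), we can append a cascade that writes its negative there. The result writes $H$ in layer $n+4$. ∎

## 4. Construction of the feedback

Put $m=2n+6$ and $N=m+n$. Then $N<M$, and $T$ is not an integer.

### Two cascades

For a smooth map $H:\mathbb R^n\to\mathbb R^n$, let
$$b^H(z)=(z_1,\dots,z_n,0,\dots,0,H_1(z),\dots,H_n(z),0,\dots),$$
with $z_i$ in position $i-1$ and $H_i(z)$ in position $m+i$.

For every compact cube $K$ there is a cascade, with $g_j=0$ for $j\ge N$, whose jumps on the inputs $b=b^H(z)$, $z\in K$, are

$$\Delta_j=0\quad(j<m),\qquad\Delta_j=b_{j+1}-b_j\quad(m\le j\le N).\tag{11}$$

Indeed, $b_{j+1}-b_j\in W_m(b)\subset W_j(b)$ by Proposition 6 and Lemma 5(b). Concatenate the corresponding cascades in the order $j=N,N-1,\dots,m$, so that each finds its lower inputs unchanged. We say that the resulting cascade *computes $H$ on $K$*.

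Fix a bounded smooth map $\chi:\mathbb R^n\to\mathbb R^n$ that is the identity on $B$. We choose two cascades, in the following order.

- The cascade $g^{(2)}$ computes $G$ on a cube containing $\chi(\mathbb R^n)$. By (C2), its jumps on *all* inputs are bounded by some constant $D$.
- The cascade $g^{(1)}$ computes $\chi$ on $K_1=[-R,R]^n$, where $R\ge nD$ and $K_1\supset B$.

The purpose of $g^{(1)}$ is to bring any output of $g^{(2)}$ back into the range where $g^{(2)}$ works correctly. This will give part (ii) of the theorem.

### The sawtooth

Let $f_*=1$ on $(-\infty,0)$, $f_*(0)=0$, and $f_*=-M$ on $(0,\infty)$. Equation (1) with feedback $f_*$ has the $T$-periodic solution
$$p(t)=t\quad(-M\le t\le1),\qquad p(t)=1-M(t-1)\quad(1\le t\le2+1/M).$$
Modulo $T$, its zeros are $0$ and $1+1/M$. Its corners occur one time unit after its zeros.

Consider parameters $\sigma_1,\sigma_2$ with
$$|\sigma_1+n+\tfrac32|<\tfrac1{10},\qquad|\sigma_2-n-5|<\tfrac1{10}.$$
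They satisfy

$$0<\sigma_2-(\sigma_1+m)<1,\qquad0<(\sigma_1+T)-(\sigma_2+m)<1.\tag{12}$$

A *chain of type $i$* is a progression $\sigma,\sigma+1,\dots,\sigma+N$ with $\sigma\in\sigma_i+T\mathbb Z$. Its first $N$ points are *read times*. To the read time $\tau=\sigma+j$ we attach the function $g_\tau=g_j^{(i)}$. Modulo $T$, exactly one read time lies on a falling branch of $p$, and it is within $1/10$ of $3/2$. No point of a chain is a corner.

The level $p(\tau)$ of a read time is also crossed in the opposite direction. We call the times of these crossings *mirror times*. Modulo $T$, the mirror time is
$$1+\frac{1-\tau}{M}\quad\text{if }\tau\in(-M,1),\qquad1-M(\tau-1)\quad\text{if }\tau\in(1,2+1/M).$$
Let $\mathcal A$ be the set of all zeros of $p$, read times and mirror times.

**Lemma 9.** *The parameters can be chosen so that the times just listed are pairwise distinct, and two of them differ by $1$ only if they are consecutive read times of one chain.*

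*Proof.* Each time is an affine function of $(\sigma_1,\sigma_2)$. Avoiding countably many lines takes care of all pairs with different gradients. The pairs with equal gradients are the following.

- *Two zeros.* They are more than $1$ apart.
- *Two read times of the same type.* They differ by $j-j'+kT$ with $|j-j'|<N<T-1$. This can be $0$ or $\pm1$ only within one chain.
- *Two mirrors of the falling read time.* They differ by a nonzero multiple of $T$.
- *Mirrors of two rising read times $\tau,\tau'$ of the same type.* If they are at most $1$ apart, they lie on one falling branch and differ by $(p(\tau)-p(\tau'))/M$, up to sign. Here $p(\tau)-p(\tau')=j-j'+kT$ with $k\in\{0,\pm1\}$ and $0<|j-j'|<M$. Since $T\notin\mathbb Z$, this is neither $0$ nor $\pm M$. ∎

Fix such parameters, and call the points of $\mathcal A+1$ *events*. The events are:

- the corners;
- the points $\sigma+j$, $1\le j\le N$, of the chains;
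- the *echoes*, which occur one unit after the mirror times.

Zeros, mirror times and initial points of chains are not events.

Modulo $T$, the echoes lie in $(2,3+1/M)$, except for one in $[2-0.6M,\,2-0.4M]$. The chain of type 2 that starts at $\sigma_2-T$ ends before $-3/2$. So the only event in $[-5/4,1/4]$ is
$$\tau_0=\sigma_1+n+1\in(-0.6,-0.4).$$

### The function $f$

Fix $F\in\mathcal N$ with $F=f_*$ outside $(-1,1)$ and $\int(F-f_*)=0$. For small $\varepsilon>0$ define

$$f(x)=F(x/\varepsilon)\Bigl(1+\sum_\tau g_\tau\Bigl(\frac{x-p(\tau)}{\varepsilon\,\dot p(\tau)}\Bigr)\Bigr),\tag{13}$$

where $\tau$ runs over the $2N$ read times modulo $T$. In what follows, all constants, including those in $O(\varepsilon)$, are independent of $\varepsilon$ and of the solution considered.

The levels $p(\tau)$ are distinct and nonzero. So for small $\varepsilon$ we have $f\in\mathcal N$, and $f=f_*$ outside a set $E$ of measure $O(\varepsilon)$. The set $E$ consists of $[-\varepsilon,\varepsilon]$ and disjoint intervals around the levels $p(\tau)$. On each of these intervals, $f-f_*$ has integral zero.

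There are also constants $0<c_-\le c_+$ such that

$$c_-q(x)\le|f(x)|\le c_+q(x),\qquad q(x):=\min(|x|/\varepsilon,1).\tag{14}$$

### The embedding

Let $Y(s,z)$ be layer $n+1$ of $g^{(1)}$ with input $b^\chi(z)$. For $z\in K_1$, (11) shows that $Y(s,z)=s$ outside a fixed bounded interval. Define
$$\iota(z)(t)=\tau_0+\varepsilon\,Y\Bigl(\frac{t-\tau_0}{\varepsilon},z\Bigr),\qquad-1\le t\le0,\quad z\in K_1.$$
The map $\iota$ is smooth. The function $\iota(z)$ equals $p$ outside an $O(\varepsilon)$-neighborhood of $\tau_0$, and it is $p+O(\varepsilon)$ everywhere. Its derivative is bounded below by a positive constant. In particular, $\iota(z)\in\Sigma$.

## 5. Proof of Theorem 1

### 5.1 Slowly oscillating solutions come close to the sawtooth

**Lemma 10.** *For small $\varepsilon$, every slowly oscillating solution has a zero $\zeta$ such that*
$$x(\zeta+t)=p(t)+O(\varepsilon),\qquad0\le t\le T+1.$$
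*If $x_0=\iota(z)$ with $z\in K_1$, one can take $\zeta=0$.*

*Proof.* **The zeros are unbounded.** Suppose that $x$ is eventually positive. Then it is eventually decreasing, and (14) gives $x(t+1)\le x(t)-c_-q(x(t))$ for large $t$. Thus $x(t)\le\varepsilon$ for some large $t$, and then $x(t+1)<0$ if $\varepsilon<c_-$. This is a contradiction. The negative case is the same.

**Small oscillations grow.** Let $\zeta<\zeta'$ be consecutive large zeros, with $x>0$ between them, say. Then $x$ increases on $[\zeta,\zeta+1]$ and decreases on $[\zeta+1,\zeta'+1]$. Put $A=x(\zeta+1)$ and $A'=-x(\zeta'+1)$. Integrating (1) gives

$$A+A'=\int_\zeta^{\zeta'}|f(x(t))|\,dt,\tag{15}$$

$$A-x(\zeta+1+s)\le c_+\,s\,q(x(\zeta+s))\qquad(0\le s\le1).\tag{16}$$

Let $\kappa=c_-/c_+$ and $A_0=c_-\kappa/36$, and assume $2\varepsilon\le A_0$. Let $s>0$ be the first value with $x(\zeta+1+s)=A/2$.

If $s\le\kappa/12$, then (16) gives $q(x)\ge A/(2c_+s)$ on $[\zeta+s,\zeta+1]$. This interval has length at least $1/2$, so (15) gives $A+A'\ge\kappa A/(4s)\ge3A$.

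If $s>\kappa/12$, we use the interval $[\zeta+1,\zeta+1+s]$ in (15) and obtain $A+A'\ge3A_0\,q(A/2)$. This is at least $3A$ when $A\le A_0$.

So the amplitude at least doubles from one half-wave to the next as long as it is at most $A_0$. Hence some half-wave has $A>A_0$.

**A unit interval of definite speed.** On such a half-wave, let $t_1\in(\zeta+1,\zeta')$ satisfy $x(t_1)=\varepsilon$. We claim that $q(x)\ge A_0/(2c_+)$ on $[t_1-1,t_1]$.

If $t_1\ge\zeta+2$, then $q(x)=1$ there. Otherwise (16) gives the bound at $t_1-1$. The bound also holds at $t_1$, and it holds in between because $x$ first increases and then decreases.

With $t_0=t_1+1$, we conclude that

$$|\dot x|\ge v\ \text{ on }[t_0-1,t_0],\qquad|x(t_0)|\le c_++\varepsilon,\tag{17}$$

for a constant $v>0$. A solution starting at $\iota(z)$ satisfies (17) with $t_0=0$, after decreasing $v$ if necessary.

**Comparison with $p$.** Let $\ell(t)$ be the measure of $\{s\in[t-1,t]:x(s)\in E\}$. By (17), $\ell(t_0)\le|E|/v$.

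On each later unit interval, $x$ has at most two monotone pieces, because its zeros are more than $1$ apart. Also $|\dot x(s)|\ge1$ unless $x(s-1)\in E$. Hence $\ell(t+1)\le\ell(t)+2|E|$. For every fixed $L$ it follows that
$$x(t)-x(s)=\int_s^tf_*(x(r-1))\,dr+O(\varepsilon),\qquad t_0\le s\le t\le t_0+L.$$

This formula and the bound on $x(t_0)$ give an upward zero within a bounded time after $t_0$. Call it $\zeta$; for $x_0=\iota(z)$ take $\zeta=0$.

Up to an error $O(\varepsilon)$ in its values, $x$ now rises with slope $1$ until $\zeta+1$. It then falls with slope $-M$ until one unit after the next zero, which is therefore at $\zeta+1+1/M+O(\varepsilon)$. It then rises with slope $1$ until one unit after the following zero, which is at $\zeta+T+O(\varepsilon)$. This proves the estimate. ∎

### 5.2 Exact rules near the sawtooth

Let $x$ be a solution with $x=p+O(\varepsilon)$ on $[t_*-1,T+1]$, where $t_*$ is $0$ or $1$. We describe it exactly on $[t_*,T+1]$.

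Fix $\delta\in(0,1/10)$ such that distinct points of $\mathcal A\cup(\mathcal A+1)$ are more than $3\delta$ apart. For small $\varepsilon$, we have $f(x(t))=f_*(p(t))$ at distance at least $\delta$ from $\mathcal A$. Thus $\dot x=\dot p$ at distance at least $\delta$ from the events. At such times
$$x(t)=p(t)+\varepsilon\,u(t)\,\dot p(t),$$
where the *phase* $u=O(1)$ is constant between consecutive events. We regard $u$ as a step function that jumps only at events. Its jumps obey three rules.

**(R1) The phase does not jump at an echo.**

Let $\alpha$ be a mirror time. It is not an event, so $x$ is affine on $[\alpha-\delta,\alpha+\delta]$, where it crosses one component of $E$ completely. Since $f-f_*$ has integral zero on that component, $x$ and $p$ have equal increments over $[\alpha+1-\delta,\alpha+1+\delta]$.

**(R2) If $\alpha$ is a zero of $p$ and $u(\alpha)=u((\alpha+1)-)=0$, then the phase does not jump at the corner $\alpha+1$.**

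Here $x=p$ on $[\alpha-\delta,\alpha+\delta]$. The same argument applies, using $\int(F-f_*)=0$.

**(R3) Along a chain $\sigma,\dots,\sigma+N$ of type $i$, the jump of $u$ at $\sigma+j$ is the jump $\Delta_j$ of $g^{(i)}$ for the input $b_k=u((\sigma+k)-)$.**

For $|s|\le\delta/\varepsilon$ put
$$y_j(s)=\frac{x(\sigma+j+\varepsilon s)-p(\sigma+j)}{\varepsilon\,\dot p(\sigma+j)}.$$
Since $\sigma$ is not an event, $\dot y_0=1$. Since $f_*(p(\sigma+j))=\dot p(\sigma+j+1)$, equations (1) and (13) give
$$\dot y_{j+1}=1+g^{(i)}_j(y_j).$$
At the endpoints, $y_j(\pm\delta/\varepsilon)=\pm\delta/\varepsilon+u((\sigma+j)\pm)$. For small $\varepsilon$, these values lie beyond all the supports. So the $y_j$ are exactly the layers of the cascade with the stated input. The argument also applies to an initial part of a chain.

### 5.3 One period

**Lemma 11.** *For $z\in K_1$, the solution starting at $\iota(z)$ first returns to $\Sigma$ at time $T$, and $\Phi^T(\iota(z))=\iota(G(\chi(z)))$.*

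*Proof.* By Lemma 10, the rules apply with $t_*=0$.

The chain starting at $\sigma_1$ is already in progress at time $0$. By the definition of $\iota$, its layer $n+1$ is the one produced by the input $b^\chi(z)$. Later layers depend on earlier ones only through layer $n+1$. So (R3) holds for the rest of this chain, with the inputs $b_0,\dots,b_{n+1}$ taken from $b^\chi(z)$.

We claim that on $[0,T+1/4]$ the phase is

$$u(t)=\begin{cases}\chi(z)_i&\text{if }\sigma_1+m+i-1<t<\sigma_1+m+i,\quad1\le i\le n,\\ G_i(\chi(z))&\text{if }\sigma_2+m+i-1<t<\sigma_2+m+i,\quad1\le i\le n,\\ 0&\text{otherwise.}\end{cases}\tag{18}$$

The function (18) starts at $0$ and has no jumps at echoes. It vanishes until after both corners, because $\sigma_1+m>5$. By (12), the inputs that it supplies to the chains starting at $\sigma_1$, $\sigma_2$ and $\sigma_1+T$ are, respectively,
$$b^\chi(z),\qquad b^G(\chi(z)),\qquad\text{an initial part of }b^\chi(G(\chi(z))).$$
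Each argument lies in the cube on which the corresponding cascade works. By (11), the jumps of (18) along these chains are exactly those required by (R3).

The rules determine each jump from earlier values of the phase. Induction over the events therefore proves (18).

In particular, $u=0$ on $[T-5/4,T+1/4]$. The only event there is $T+\tau_0$, where layer $n+1$ is $Y(\cdot,G(\chi(z)))$. Thus $x_T=\iota(G(\chi(z)))$.

Finally, $x$ is $O(\varepsilon)$-close to $p$ and equals $p$ near the zeros of $p$. So its first upward zero after $0$ is $T$. ∎

### 5.4 Capture

**Lemma 12.** *If a solution satisfies $x=p+O(\varepsilon)$ on $[0,T+1]$, then $x_{T-x(T)}\in\iota(K_1)$.*

*Proof.* The rules apply with $t_*=1$. Along the chain starting at $\sigma_2$, all jumps have size at most $D$, whatever the inputs are.

Consider the chain of type 1 starting at $\sigma=\sigma_1+T$, with inputs $b_j$ and jumps $\Delta_j$. For $0\le j<n$, (12) and (R1) show that the only possible jump of $u$ strictly between $\sigma+j$ and $\sigma+j+1$ is at $\sigma_2+m+j+1$. For $j=n$ there is none. Hence
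$$|b_{j+1}-b_j-\Delta_j|\le D\quad(0\le j<n),\qquad b_{n+1}=b_n+\Delta_n.$$

We show by induction that $\Delta_j=0$ for $j\le n$. If the earlier jumps vanish, then $|b_i-b_j|\le nD\le R$ for $i<j$. So $(b_0-b_j,\dots,b_{j-1}-b_j)$ is an initial part of $b^\chi(z')$ for some $z'\in K_1$. By (C1) and (11), $\Delta_j=0$.

Put $u_0=b_n=b_{n+1}$ and $z=(b_0-u_0,\dots,b_{n-1}-u_0)\in K_1$. By (C1), layer $n+1$ is $Y(s+u_0,z)$. The phase equals $u_0$ throughout $[T-5/4,T+1/4]$. Therefore $x(T)=\varepsilon u_0$ and $x_{T-\varepsilon u_0}=\iota(z)$. ∎

### 5.5 Conclusion

Only finitely many smallness conditions on $\varepsilon$ are used in this section. Fix $\varepsilon$ satisfying all of them.

Since $\chi$ is the identity on $B$, Lemma 11 gives (i).

For $1\le i\le n$, choose $s_i\in(\sigma_1+m+i-1,\sigma_1+m+i)$ at distance at least $\delta$ from the events. Let $x^\phi$ denote the solution starting at $\phi$. The map
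$$\phi\longmapsto\Bigl(\frac{x^\phi(s_i)-p(s_i)}{\varepsilon\,\dot p(s_i)}\Bigr)_{i=1}^n$$
is smooth on $\mathcal C$. By (18), it is a left inverse of $\iota$ on $B$. So $\iota|_B$ is an embedding.

By Lemmas 10 and 12, every slowly oscillating solution reaches $\iota(K_1)$. By Lemma 11, it lies in $\iota(B)$ one period later. This proves (ii).

For (iii), let $U$ be the open set of $\phi$ whose solution differs by less than $\varepsilon$, on $[0,T+1]$, from some solution starting in $\iota(B)$. By Lemmas 12 and 11, the function $t(\phi)=2T-x^\phi(T)$ has the required properties. ∎

## 6. Proofs of the corollaries

We use the standard facts that each $\Phi^t$ is smooth and that the semiflow is jointly $C^r$ for $t>r$.

**Proof of Corollary 2.** Embed $Q$ in some $\mathbb R^n$, which fixes $T$. Let $\pi$ be a tubular retraction onto $Q$. Choose a compactly supported smooth $G$ equal to $h\circ\pi$ near $Q$, and apply Theorem 1.

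The map
$$e(z,t)=\Phi^t(\iota(z))=\Phi^{t+kT}(\iota(h^{-k}z)),\qquad z\in Q,\quad k\ge0,$$
is smooth, since $k$ is arbitrary. It descends to the suspension of $h$ and intertwines the suspension flow with $\Phi^t$.

Suppose two points have the same image under $e$. Flow both forward until one lies in $Q\times\{0\}$. Their common image is then in $\Sigma$, so by (i) the other point also lies in $Q\times\{0\}$. Since $\iota$ is injective, the points coincide.

Along $Q\times\{0\}$ the map $e$ is an immersion, because $\iota$ immerses $Q$ into the hyperplane $\{\phi(0)=0\}$ and $\dot x(0)=1$. The suspension flow carries $\ker De$ injectively into $\ker De$, so $e$ is an immersion everywhere. Hence $e$ is an embedding. Let $\mathcal M$ be its image.

A point near $\mathcal M$ comes near $\iota(Q)$ within time $T$. By (iii), it reaches a point $\iota(z)$ with $z$ near $Q$ within a further time $3T$. One period later it lies in $\iota(Q)$.

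For a vector field $X$, take $h$ to be its time-$T$ map. The suspension is then conjugate to the stated product flow. ∎

**Proof of Corollary 3.** A flow with a global cross-section is smoothly orbit equivalent to a suspension. So (a) implies (b), by Corollary 2.

Conversely, let $\mathcal M$ be a manifold as in (b). It does not contain the zero solution. A solution in $\mathcal M$ without zeros on a half-line would be monotone near the infinite end of that half-line and would tend to $0$ there. This is impossible because $\mathcal M$ is compact. Zeros alternate in direction, so every orbit meets $\Sigma$ in both time directions.

On $\mathcal M$, the condition $\phi(0)=0$ implies that $\phi$ has no zero in $[-1,0)$. Hence
$$\mathcal M\cap\Sigma=\mathcal M\cap\{\phi(0)=0,\ \phi(-1)<0\}=\mathcal M\cap\{\phi(0)=0,\ \phi(-1)\le0\}.$$
This set is compact, and $\dot x(0)=f(\phi(-1))>0$ on it. It is therefore a global cross-section. ∎

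**Proof of Corollary 4.** We use the persistence theorem of Bates, Lu and Zeng [1]. Let a semiflow on a Banach space have $C^1$ time maps and a compact, connected, normally hyperbolic invariant $C^2$ manifold. Consider perturbations that, near this manifold, are $C^1$-small at one sufficiently large time $t_1$ and $C^0$-small for $0\le t\le t_1$. The theorem says that the manifold persists as a $C^1$-close normally hyperbolic invariant $C^1$ manifold. It is attracting if there is no unstable bundle.

By Corollary 2, along $\mathcal M$ the derivative $D\Phi^{5T}$ has range in the tangent bundle of $\mathcal M$ and is invertible on that bundle. Its kernels form a continuous invariant complement, on which $D\Phi^t=0$ for $t\ge5T$. So $\mathcal M$ is normally hyperbolic with no unstable bundle.

Write $f(x)=-x\,r(x)^2$ with $r$ smooth and positive. Approximate $r$ in $C^1$ on a large compact interval by a polynomial $\tilde r$, and put
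$$\tilde f(x)=-x\bigl(\tilde r(x)^2+\eta\bigr)$$
with small $\eta>0$. For small $\mu$, the persistence theorem applies to the perturbed equation.

The perturbed manifold meets $\{\phi(0)=0\}$ transversally near $\iota(Q)$, in a submanifold $C^1$-close to $\iota(Q)$. The two semiflows are jointly $C^1$-close for times near $T>1$. Hence the return map on this submanifold is $C^1$ conjugate to a map in $\mathcal U$, provided the perturbation is small enough. ∎
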